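\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Direct products and finite quotients]{Finite quotients detect direct products among finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G_1,\dots,\G_n$ be finitely presented, residually finite groups with positive first $\ell^2$-Betti number. We prove that every finitely presented, residually finite group with the same finite quotients as $\G_1\times\dots\times\G_n$ is a direct product $\La_1\times\dots\times\La_n$ with $\wh{\La}_i\cong\wh{\G}_i$. This fails for finitely generated groups, and it can fail if a single factor has vanishing first $\ell^2$-Betti number. We obtain a corresponding result for all finitely presented subdirect products that meet each factor in an infinite subgroup. Along the way we show that such a subdirect product of type $\FP_k(\Q)$ virtually surjects onto any $k$ of the factors. This extends theorems of Bridson--Howie--Miller--Short and Kochloukova from limit groups to all groups with positive first $\ell^2$-Betti number.
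\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A direct product decomposition of a group $\La$ induces one of its profinite completion $\wh{\La}$. The converse fails badly. Platonov and Tavgen' \cite{PT} found a directly indecomposable, finitely generated group with the same finite quotients as $F_4\times F_4$, and Bridson and Grunewald \cite{BG} found finitely presented examples with a hyperbolic group in place of the free group $F_4$. Against this background, Bridson, Reid and Spitler \cite{BRS} discovered groups $\G\times\G$ that are determined by their finite quotients among finitely presented, residually finite groups, but not among finitely generated ones. Their groups $\G$ are central extensions of a few arithmetic triangle groups, and their proof rests on the Galois rigidity of those triangle groups \cite{BMRS1,BMRS2}.

We shall show that the splitting of products which underlies their theorem is a general phenomenon and does not require arithmetic. It is governed by the first $\ell^2$-Betti number $\bb$.

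\begin{theorem}\label{t:main}
Let $\G_1,\dots,\G_n$ be finitely presented, residually finite groups with $\bb(\G_i)>0$. Let $\La$ be a finitely presented, residually finite group, and fix an isomorphism $\wh{\La}\cong\wh{\G}_1\times\dots\times\wh{\G}_n$. Then
$$\La=\La_1\times\dots\times\La_n,\qquad\text{where }\La_i=\La\cap\wh{\G}_i,$$
and the inclusion $\La_i\hookrightarrow\wh{\G}_i$ induces an isomorphism $\wh{\La}_i\cong\wh{\G}_i$.
\end{theorem}

Nothing is assumed about $\La$ beyond finite presentability, and type $\FP_2(\Q)$ would do. The hypothesis on the factors is satisfied by non-elementary Fuchsian groups, non-abelian limit groups, groups of deficiency at least $2$, and all non-trivial free products other than the infinite dihedral group. The factors need not be linear, hyperbolic, subgroup separable or cohomologically good.

We call a group \emph{profinitely rigid among finitely presented groups} if it is isomorphic to every finitely presented, residually finite group with the same profinite completion.

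\begin{corollary}\label{c:rigid}
Consider the finitely presented, residually finite groups that have $\bb>0$ and are profinitely rigid among finitely presented groups. Every finite direct product of such groups is profinitely rigid among finitely presented groups.
\end{corollary}

It is conjectured in \cite{BRS} that $F_r\times F_r$ is profinitely rigid among finitely presented groups. The authors point out that rigidity of $F_r$ would leave a further difficulty to be overcome. Corollary \ref{c:rigid} removes that difficulty, for any number of factors.

Neither finite presentability nor the condition on the factors can be dropped from Theorem \ref{t:main}. The following statement comes from the constructions of \cite{PT,BG,BHMS2}.

\begin{proposition}\label{p:sharp}
\begin{enumerate}
\item If $\G_1$ and $\G_2$ are as in Theorem \ref{t:main} and both map onto $F_4$, then there is a finitely generated, residually finite group with completion $\wh{\G}_1\times\wh{\G}_2$ that is not a direct product of two infinite groups.
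\item There are a residually finite hyperbolic group $H$ and a finitely presented, residually finite group with completion $\wh{F}_4\times\wh{H}$ that is not a direct product of two infinite groups.
\end{enumerate}
\end{proposition}

Theorem \ref{t:main} extends to subdirect products. Recall that $S\le B_1\times\dots\times B_n$ is \emph{subdirect} if it projects onto each $B_i$. We say that it is \emph{full} if each $S\cap B_i$ is infinite.

\begin{theorem}\label{t:genus}
Let $\G_1,\dots,\G_n$ be as in Theorem \ref{t:main} and let $\G\le\prod\G_i$ be a finitely presented, full subdirect product. Then $\wh{\G}$ embeds in $\prod\wh{\G}_i$. If $\La$ is a finitely presented, residually finite group and we identify $\wh{\La}$ with $\wh{\G}$ by any isomorphism, then
$$\La=\wh{\G}\cap(\La_1\times\dots\times\La_n),$$
where $\La_i$ is the projection of $\La$ to $\wh{\G}_i$. Moreover $\wh{\La}_i\cong\wh{\G}_i$.
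\end{theorem}

This covers the finitely presented Stallings--Bieri groups and, more generally, all finitely presented full subdirect products of non-abelian limit groups. There is also a version for central extensions, which applies to products of Seifert fibred spaces (Corollary \ref{c:seifert}).

Two further theorems account for the two appearances of finite presentability in the proof. The first turns quotients of $\wh{\La}$ into quotients of $\La$. The term \emph{positive Betti gradient} is explained in Definition \ref{d:gradient}. It applies to $\wh{\G}$ whenever $\G$ is finitely presented and residually finite with $\bb(\G)>0$.

\begin{theorem}\label{t:descent}
Let $\La$ be a residually finite group of type $\FP_2(\Q)$, and let $\pi\colon\wh{\La}\to G$ be a continuous epimorphism with topologically finitely generated kernel. If $G$ has positive Betti gradient, then $\La\cap\ker\pi$ is dense in $\ker\pi$. Equivalently, $G$ is the profinite completion of $\pi(\La)$.
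\end{theorem}

For $n=2$, this exhibits the group $\La$ of Theorem \ref{t:main} as a subgroup of a product $\La_1\times\La_2$ whose inclusion induces an isomorphism of completions, that is, as the smaller member of a \emph{Grothendieck pair}. The second theorem, in which no profinite groups appear, shows that this subgroup cannot be proper.

\begin{theorem}\label{t:subdirect}
Let $B_1,\dots,B_n$ be finitely generated groups with $\bb(B_i)>0$, and let $S\le\prod B_i$ be a full subdirect product. If $S$ is of type $\FP_k(\Q)$, with $k\le n$, then the projection of $S$ to the product of any $k$ of the factors has finite index. In particular, if $S$ is of type $\FP_n(\Q)$ then it has finite index in $\prod B_i$.
\end{theorem}

For two free groups this goes back to Baumslag and Roseblade \cite{BR}. For non-abelian limit groups, the cases $k=2$ and $k=n$ are central results of Bridson, Howie, Miller and Short \cite{BHMS1,BHMS2}, and the general case is due to Kochloukova \cite{Ko}; see also \cite{Ku}. Those proofs rely on actions on trees and on the subgroup structure of limit groups. Ours uses neither, though it does not recover the variants in which one assumes only that finite-index subgroups have finite-dimensional homology.

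Let us compare these results with other work on recognizing decompositions from finite quotients. Besides \cite{BRS}, the closest is that of Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite{HLPSV}, who recognize products of surface groups and certain of their subdirect products within the class of K\"ahler groups. Jaikin-Zapirain, Souza and Zalesski \cite{JSZ} recognize free products among subgroup separable graphs of virtually free groups with virtually cyclic edge groups. In both cases the unknown group is taken from a class with a strong structure theory. Theorem \ref{t:main} is closer in form to the product rigidity theorems for orbit equivalence and von Neumann algebras \cite{MS,CdSS}, although the methods are different.

We now outline the proofs. Bridson, Conder and Reid \cite{BCR} used L\"uck's approximation theorem \cite{Lu} to show that $\bb$ is a profinite invariant of finitely presented groups. We use a different feature of that theorem: the growth rate of the first Betti number along a chain of finite-index normal subgroups of $\La$ depends only on the intersection of the chain. If $\La\cap\ker\pi$ were not dense in $\ker\pi$, we could find two chains with this intersection whose growth rates differ by a factor of at least $2$. This proves Theorem \ref{t:descent}.

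For Theorem \ref{t:subdirect}, write $D$ for the product of $k$ factors and $P$ for the image of $S$ in $D$. We take an $\ell^2$-cocycle on each factor and evaluate the cup product on $k$-dimensional cycles of $S$. Type $\FP_k(\Q)$ confines the values to a subspace of $\ell^2D$ that has finite dimension over $P$. On the other hand, the cycles carried by $\prod(S\cap B_i)$ already produce a non-zero subspace that is invariant under all of $D$. Such a subspace has finite dimension over $P$ only if $[D:P]$ is finite. The argument is modelled on the theorem of Gaboriau \cite{Ga}, as treated by Peterson and Thom \cite{PeT}, that an infinite, finitely generated, normal subgroup of a group with $\bb>0$ has finite index. The plan of first producing a Grothendieck pair and then ruling it out by separability is that of \cite{BRS}, where the separability comes from \cite{BW}.

\section{Preliminaries}\label{s:prelim}

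We regard a residually finite group as a subgroup of its profinite completion, and a bar denotes closure. A profinite group is called finitely generated if it is topologically finitely generated. For $K\lhd\La$ one has $\wh{\La/K}=\wh{\La}/\overline{K}$. We write $\gamma_m(X)$ for the terms of the lower central series of $X$, starting from $\gamma_1(X)=X$, and $X^{(m)}$ for the terms of the derived series. In profinite groups these are taken to be closed.

A group $\La$ is of type $\FP_k(\Q)$ if $\Q$ has a resolution by free $\Q\La$-modules that are finitely generated in degrees at most $k$. For $k\ge1$ such a group is finitely generated. Finitely presented groups are of type $\FP_2(\Q)$.

\subsection{Betti gradients}

Fix a prime $p$. For a finitely generated profinite group $U$, let $b_1(U)$ be the dimension of the space of continuous homomorphisms $U\to\Q_p$. If $U=\wh{N}$ with $N$ finitely generated, then $b_1(U)=b_1(N)$. If $M$ is a closed normal subgroup of $U$ generated by $d$ elements, then
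\begin{equation}\label{e:betti}
b_1(U/M)\le b_1(U)\le b_1(U/M)+d.
\end{equation}

\begin{definition}\label{d:gradient}
A finitely generated profinite group $G$ has \emph{positive Betti gradient} if it has a descending sequence of open normal subgroups $U_i$, with trivial intersection, such that $\limsup_i b_1(U_i)/[G:U_i]>0$.
\end{definition}

Such a group is infinite, so $[G:U_i]\to\infty$.

\subsection{Approximation}

We need two published results. The first is L\"uck's theorem in its form for matrices.

\begin{theorem}[\cite{Lu}]\label{t:luck}
Let $B$ be a countable group and let $B_1\ge B_2\ge\cdots$ be normal subgroups of finite index with trivial intersection. For every finite matrix $A$ over $\Q B$, the rank of $A$ acting on $\Q[B/B_i]$, divided by $[B:B_i]$, converges to the von Neumann rank of $A$ acting on $\ell^2B$.
\end{theorem}

\begin{corollary}\label{c:luck}
Let $\La$ be of type $\FP_2(\Q)$ and let $N_1\ge N_2\ge\cdots$ be normal subgroups of finite index. Then $\lim_i b_1(N_i)/[\La:N_i]$ exists and depends only on $K=\bigcap N_i$. If $K=1$, it equals $\bb(\La)$.
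\end{corollary}

\begin{proof}
Take a free resolution $C_*$ of $\Q$ that is finitely generated in degrees at most $2$. By Shapiro's lemma, $b_1(N_i)$ is the dimension of the first homology of $\Q[\La/N_i]\otimes_{\Q\La}C_*$. Apply Theorem \ref{t:luck} to the images of the first two boundary matrices over $\Q[\La/K]$.
\end{proof}

In particular, if $\G$ is finitely presented and residually finite with $\bb(\G)>0$, then $\wh{\G}$ has positive Betti gradient. For finitely generated groups one inequality survives.

\begin{theorem}[L\"uck--Osin \cite{LO}]\label{t:LO}
If $B$ is finitely generated and $B_1\ge B_2\ge\cdots$ are normal subgroups of finite index with trivial intersection, then $\bb(B)\ge\limsup_i b_1(B_i)/[B:B_i]$.
\end{theorem}

\subsection{Von Neumann dimension}\label{ss:dim}

Our reference here is \cite{LuB}. For a countable group $B$, let $\LL B$ be the von Neumann algebra generated by the left translations of $\ell^2B$, with trace $\tau(a)=\langle a\delta_1,\delta_1\rangle$. It is the commutant of the right translations. For a subgroup $N\le B$ we regard $\LL N$ as a subalgebra of $\LL B$.

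Let $P\le D$ be countable groups, and let $\mathcal V\subset\ell^2D$ be a closed subspace invariant under left translation by $P$, with orthogonal projection $\mathrm{pr}$. Its von Neumann dimension is
$$\dim_P\mathcal V=\sum_{Px\in P\backslash D}\langle\mathrm{pr}\,\delta_x,\delta_x\rangle .$$
This dimension is monotone, and the closure of $\LL P\xi_1+\dots+\LL P\xi_t$ has dimension at most $t$, for any vectors $\xi_j\in\ell^2D$.

\begin{lemma}\label{l:index}
If the closure of $\LL P\xi_1+\dots+\LL P\xi_t$ contains a non-zero closed subspace $\mathcal V$ that is invariant under left translation by $D$, then $[D:P]<\infty$.
\end{lemma}

\begin{proof}
The projection onto $\mathcal V$ commutes with left translations, so $\langle\mathrm{pr}\,\delta_x,\delta_x\rangle=\|\mathrm{pr}\,\delta_x\|^2$ is independent of $x\in D$. Its value $\epsilon$ is positive because $\mathcal V\ne0$. Thus $\epsilon\,[D:P]=\dim_P\mathcal V\le t$.
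\end{proof}

A \emph{cocycle} on $B$ will mean a map $c\colon B\to\ell^2B$ with $c(gh)=c(g)+g\,c(h)$. If $X$ is a finite generating set of $B$, the cocycles form a closed subspace of $(\ell^2B)^X$. One has $\bb(B)>0$ if and only if the coboundaries $g\mapsto(g-1)\xi$ are not dense in this subspace. Amenable groups, and so virtually solvable groups, have $\bb=0$.

\section{From profinite quotients to discrete ones: proof of Theorem \ref{t:descent}}\label{s:descent}

Write $M=\ker\pi$ and $K=\La\cap M$. The closed normal subgroup $\overline K$ is the intersection of the open normal subgroups of $\wh{\La}$ that contain it. So we fix an open normal subgroup $W$ containing $K$ and prove that $M\le W$. Let $s=[M:M\cap W]$. The group $M\cap W$ is open in $M$, so it is generated by some finite number $d$ of elements.

Choose $U_i\lhd G$ as in Definition \ref{d:gradient}, put $\alpha=\limsup_i b_1(U_i)/[G:U_i]>0$, and define
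$$V_i=\pi^{-1}(U_i),\qquad W_i=W\cap V_i .$$
The chains $\La\cap V_i$ and $\La\cap W_i$ both have intersection $K$. Their terms have profinite completions $V_i$ and $W_i$ respectively. By Corollary \ref{c:luck}, there is a number $\beta$ with
$$\lim_i\frac{b_1(V_i)}{[\wh{\La}:V_i]}=\beta=\lim_i\frac{b_1(W_i)}{[\wh{\La}:W_i]}.$$
Since $[\wh{\La}:V_i]=[G:U_i]$ and $b_1(V_i)\ge b_1(U_i)$, the first limit gives $\beta\ge\alpha$.

By compactness, $U_i$ lies in the open subgroup $\pi(W)$ for all large $i$. For these $i$ we have $\pi(W_i)=U_i$, so there is an exact sequence
$$1\to M\cap W\to W_i\to U_i\to1$$
and $V_i=W_iM$. It follows that $[\wh{\La}:W_i]=s\,[G:U_i]$, and by \eqref{e:betti} that $b_1(W_i)\le b_1(U_i)+d$. The second limit therefore gives $\beta\le\alpha/s$.

As $\alpha>0$, we conclude that $s=1$. Hence $M=\overline K$, and $\pi(\La)=\La/K$ has completion $\wh{\La}/\overline K=G$. \qed

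\medskip
Combining this with Theorem \ref{t:LO}, applied to the subgroups $\pi(\La)\cap U_i$, we get:

\begin{corollary}\label{c:descent}
In the setting of Theorem \ref{t:descent}, $\bb(\pi(\La))>0$.
\end{corollary}

\section{Periods of cocycles}\label{s:periods}

Let $c$ be a cocycle on a countable group $B$ and let $N\le B$. An \emph{$N$-cycle} is a finitely supported family $z=(a_g)_{g\in N}$ of elements of $\LL N$ such that $\sum_g a_g(g-1)=0$. In other words, $z$ is a $1$-cycle of the bar complex of $N$ with coefficients in the right module $\LL N$. The \emph{period} of $c$ on $z$ is
$$c(z)=\sum_g a_g\,c(g)\in\ell^2B .$$
The periods on $N$-cycles form a linear subspace, whose closure we denote by $\Per(c,N)$.

We shall use the following observation twice. For a finite set $F\subset N$, consider the operator
$$\partial_F\colon\ell^2B\to(\ell^2B)^F,\qquad \xi\mapsto((g-1)\xi)_{g\in F},$$
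and let $A_F$ be the orthogonal projection onto the kernel of $\partial_F\partial_F^*$, which is the orthogonal complement of the image of $\partial_F$. Then $A_F$ is a matrix over $\LL N$. Each of its rows is an $N$-cycle, because $A_F\partial_F=0$. Moreover, every row $a\in(\LL B)^F$ with $a\,\partial_F=0$ satisfies $a=aA_F$.

\begin{lemma}\label{l:exists}
If $B$ is finitely generated and $\bb(B)>0$, then there is a cocycle $c$ with $\Per(c,B)\ne0$.
\end{lemma}

\begin{proof}
Let $X$ be a finite generating set. There is a non-zero cocycle $c\in(\ell^2B)^X$ orthogonal to the image of $\partial_X$. Then $A_Xc=c\ne0$, so $c$ has a non-zero period on some row of $A_X$.
\end{proof}

The non-vanishing in the next proposition is a form of the fact that restriction to an infinite normal subgroup is injective on first $\ell^2$-cohomology (cf.\ \cite{PeT}). We give a direct proof.

\begin{proposition}\label{p:periods}
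Let $N$ be an infinite normal subgroup of $B$ and let $c$ be a cocycle with $\Per(c,B)\ne0$. Then $\Per(c,N)$ is non-zero and is invariant under left translation by $B$.
\end{proposition}

\begin{proof}
For $b\in B$ and $g\in N$, the cocycle identity gives
\begin{equation}\label{e:conj}
c(bgb^{-1})=b\,c(g)-(bgb^{-1}-1)\,c(b).
\end{equation}
If $z=(a_g)$ is an $N$-cycle, then so is the family $z'$ that has coefficient $ba_gb^{-1}$ at $bgb^{-1}$. By \eqref{e:conj},
$$c(z')=b\,c(z)-b\Big(\sum_ga_g(g-1)\Big)b^{-1}c(b)=b\,c(z).$$
This proves invariance.

Suppose now that $\Per(c,N)=0$. Let $J$ be the left ideal of $\LL B$ generated by the elements $g-1$ with $g\in N$. If $F\subset N$ is finite and $a\in(\LL B)^F$ satisfies $\sum a_g(g-1)=0$, then $a=aA_F$ is an $\LL B$-linear combination of $N$-cycles, and so $\sum a_gc(g)=0$. Hence there is a well-defined $\LL B$-linear map
$$\theta\colon J\to\ell^2B,\qquad\theta(g-1)=c(g)\quad(g\in N).$$
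For $g\in N$ and $b\in B$ we have $(g-1)(b-1)=b(b^{-1}gb-1)-(g-1)\in J$. Expanding $c(gb)=c(b\cdot b^{-1}gb)$ in two ways shows that $b\,c(b^{-1}gb)-c(g)=(g-1)c(b)$. By linearity,
\begin{equation}\label{e:theta}
x(b-1)\in J\quad\text{and}\quad\theta(x(b-1))=x\,c(b)\qquad\text{for all }x\in J,\ b\in B.
\end{equation}

Next we claim that, for every $\epsilon>0$, the ideal $J$ contains a projection $e$ with $\tau(e)>1-\epsilon$. For a finite set $F\subset N$, the positive operator $\Delta=\sum_{g\in F}(g-1)^*(g-1)$ lies in $J$. Its kernel consists of the vectors fixed by $\langle F\rangle$, so the projection onto the kernel has trace $1/|\langle F\rangle|$, read as $0$ if $\langle F\rangle$ is infinite. As $N$ is infinite, we may choose $F$ so that this trace is less than $\epsilon$. For small $\delta>0$, the spectral projection $e=1_{[\delta,\infty)}(\Delta)$ then has trace greater than $1-\epsilon$. It lies in $J$ because it has the form $f(\Delta)\Delta$ for a bounded Borel function $f$.

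Finally, let $z=(a_b)$ be a $B$-cycle, supported on a set of $m$ elements. The projection onto $\ker((1-e)a_b^*)$ has trace at least $\tau(e)$. So the projection $q$ onto the intersection of these $m$ kernels has trace greater than $1-m\epsilon$. For each $b$ we have $qa_b(1-e)=0$, and hence $qa_b=qa_be\in J$. By \eqref{e:theta},
$$q\,c(z)=\sum_b\theta\big(qa_b(b-1)\big)=\theta(0)=0.$$
As $\epsilon\to0$ the projections $q$ converge strongly to $1$, so $c(z)=0$. This contradicts $\Per(c,B)\ne0$.
\end{proof}

We record a well-known consequence for use in Section \ref{s:pairs}.

\begin{corollary}\label{c:commute}
A finitely generated group $B$ with $\bb(B)>0$ is not generated by two infinite subgroups that commute with each other.
\end{corollary}

\begin{proof}
Suppose that $N$ and $N'$ are such subgroups, so that $N$ is normal. For any cocycle $c$ we have $(h-1)c(g)=(g-1)c(h)$ whenever $g\in N$ and $h\in N'$. Since $h$ commutes with $\LL N$, every period of $c$ on an $N$-cycle is fixed by the infinite group $N'$, and is therefore zero. This contradicts Lemma \ref{l:exists} and Proposition \ref{p:periods}.
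\end{proof}

\section{Subdirect products: proof of Theorem \ref{t:subdirect}}\label{s:subdirect}

We prove a statement in which the group of type $\FP_k(\Q)$ need not embed in the product.

\begin{theorem}\label{t:cup}
Let $\La$ be a group of type $\FP_k(\Q)$, and for $i=1,\dots,k$ let $\pi_i\colon\La\to B_i$ be an epimorphism with $\bb(B_i)>0$. Suppose that $\La$ has pairwise commuting normal subgroups $N_1,\dots,N_k$ such that $\pi_i(N_i)$ is infinite and $\pi_j(N_i)=1$ for $j\ne i$. Then the image of $\La$ in $B_1\times\dots\times B_k$ has finite index.
\end{theorem}

\begin{proof}
Let $D=B_1\times\dots\times B_k$, let $P$ be the image of $\La$, and put $N_i'=\pi_i(N_i)$. Then $N_i'$ is an infinite normal subgroup of $B_i$, and $N_1'\times\dots\times N_k'\le P$. By Lemma \ref{l:exists} and Proposition \ref{p:periods}, there are cocycles $c_i$ on $B_i$ for which $\Per(c_i,N_i')$ is non-zero and $B_i$-invariant. Identify $\ell^2D$ with the Hilbert tensor product of the spaces $\ell^2B_i$, and let
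$$\mathcal V=\Per(c_1,N_1')\,\overline\otimes\cdots\overline\otimes\,\Per(c_k,N_k')\subset\ell^2D .$$
This is a non-zero closed subspace, invariant under left translation by $D$.

Through $\La\to P$, we regard $\ell^2D$ as a left $\La$-module and $\LL P$ as a right $\La$-module. Form the cup product
$$\omega=\pi_1^*[c_1]\cup\dots\cup\pi_k^*[c_k]\in H^k(\La;\ell^2D).$$
The action map $\LL P\otimes_{\La}\ell^2D\to\ell^2D$ gives an evaluation map
$$\langle\omega,-\rangle\colon H_k(\La;\LL P)\to\ell^2D .$$
We compute its image in two ways.

First use a free $\Q\La$-resolution $C_*$ of $\Q$ in which $C_k$ has a finite basis $\sigma_1,\dots,\sigma_t$. Represent $\omega$ by a homomorphism $C_k\to\ell^2D$, and let $\xi_j$ be the image of $\sigma_j$. Every homology class is represented by a chain $\sum_ja_j\otimes\sigma_j$ with $a_j\in\LL P$, on which $\omega$ takes the value $\sum_ja_j\xi_j$. So the image of $\langle\omega,-\rangle$ is contained in $\LL P\xi_1+\dots+\LL P\xi_t$.

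Now let $z_i$ be an $N_i'$-cycle, for each $i$. Lifting the elements of its support to $N_i$, we obtain a class $\tilde z_i\in H_1(N_i;\LL N_i')$ on which the pullback of $c_i$ takes the value $c_i(z_i)$. Because the $N_i$ commute, multiplication is a homomorphism $\mu\colon N_1\times\dots\times N_k\to\La$. Together with the natural map $\LL N_1'\otimes\dots\otimes\LL N_k'\to\LL P$, it sends the cross product $\tilde z_1\times\dots\times\tilde z_k$ to a class $z\in H_k(\La;\LL P)$. The composite $\pi_i\circ\mu$ factors through the $i$-th coordinate. Hence $\mu^*\omega$ is the cross product of the pullbacks of the classes $[c_i]$ to the groups $N_i$, and
$$\langle\omega,z\rangle=\pm\,c_1(z_1)\otimes\dots\otimes c_k(z_k).$$
These vectors span a dense subspace of $\mathcal V$.

Thus $\mathcal V$ lies in the closure of $\LL P\xi_1+\dots+\LL P\xi_t$, and Lemma \ref{l:index} shows that $[D:P]<\infty$.
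\end{proof}

Theorem \ref{t:subdirect} follows on taking $\La=S$ and $N_i=S\cap B_i$, for the $k$ chosen values of $i$.

A subgroup of a direct product is said to be \emph{virtually surjective on pairs} if its projection to every pair of factors has finite index. The consequences of this condition that we need come from \cite{BHMS2}. We include the short proof, since our factors are not known to be finitely presented.

\begin{lemma}\label{l:vsp}
Let $n\ge2$, let $B_1,\dots,B_n$ be finitely generated, and let $S\le\prod B_i$ be virtually surjective on pairs, with projections $p_i\colon S\to B_i$. Then
\begin{enumerate}
\item $S$ contains $\gamma_{n-1}(B_i^0)$ for some normal subgroup $B_i^0\lhd B_i$ of finite index;
\item $S$ is closed in the profinite topology of $\prod B_i$;
\item each $\ker p_i$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ne i$, the subgroup $p_i(\ker p_j)$ has finite index in $B_i$. Let $B_i^0$ be a normal subgroup of finite index that is contained in all $n-1$ of these. Given elements $x_j\in B_i^0$ for $j\neq i$, lift each $x_j$ to $\ker p_j$. The iterated commutator of the lifts has trivial $j$-th coordinate for every $j\ne i$, and its $i$-th coordinate is the iterated commutator of the $x_j$. This proves (1).

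The group $\prod_i B_i/\gamma_{n-1}(B_i^0)$ is finitely generated and virtually nilpotent, so all of its subgroups are finitely generated and closed in the profinite topology. Thus (2) follows from (1).

For (3), let $L=\ker p_i$. For $j\ne i$, the group $p_j(L)$ has finite index in $B_j$, so it is finitely generated. Its quotient by $\gamma_{n-1}(B_j^0)$ is virtually nilpotent, hence finitely presented. Therefore $\gamma_{n-1}(B_j^0)$ is the normal closure of a finite set in $p_j(L)$, and so also in $L$. There is a finitely generated subgroup $L_0\le L$ that contains these finite sets and maps onto each $p_j(L)$ and onto $L/\prod_{j\ne i}\gamma_{n-1}(B_j^0)$. Such a subgroup contains each $\gamma_{n-1}(B_j^0)$, so $L_0=L$.
\end{proof}

Conversely, a subgroup of a product of finitely presented groups that is virtually surjective on pairs is finitely presented \cite[Theorem A]{BHMS2}. So we obtain the following characterization.

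\begin{corollary}
For a full subdirect product of at least two finitely presented groups with $\bb>0$, the following are equivalent: being finitely presented; being of type $\FP_2(\Q)$; being virtually surjective on pairs.
\end{corollary}

\section{Recognizing products: proofs of Theorems \ref{t:main} and \ref{t:genus}}\label{s:main}

Both theorems are cases of the following result, whose hypotheses involve only $\wh{\La}$ and the finiteness type of $\La$.

\begin{theorem}\label{t:general}
Let $\La$ be a residually finite group of type $\FP_2(\Q)$, let $G_1,\dots,G_n$ be profinite groups with positive Betti gradient, and let
$$\pi=(\pi_1,\dots,\pi_n)\colon\wh{\La}\to G_1\times\dots\times G_n$$
be a continuous homomorphism. Assume that
\begin{enumerate}
\item[(a)] each $\pi_i$ is surjective, with finitely generated kernel;
\item[(b)] $\ker\pi$ is central;
\item[(c)] for each $i$, the image of $\pi$ contains $U_i^{(m)}$ for some open subgroup $U_i\le G_i$ and some $m$.
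\end{enumerate}
Put $\La_i=\pi_i(\La)$. Then $\wh{\La}_i=G_i$ for each $i$, and
$$\pi(\La)=\pi(\wh{\La})\cap(\La_1\times\dots\times\La_n).$$
\end{theorem}

\begin{proof}
Let $M_j=\ker\pi_j$ and $K_j=\La\cap M_j$. By Theorem \ref{t:descent} and Corollary \ref{c:descent}, we know that $K_j$ is dense in $M_j$, that $\wh{\La}_j=G_j$, and that $\bb(\La_j)>0$. If $n=1$ there is nothing more to prove, so assume $n\ge2$.

We construct subgroups to which Theorem \ref{t:cup} applies. For each $i$, list the indices other than $i$ as $j_1,\dots,j_{n-1}$ and put
$$R_i=[\,\cdots[[K_{j_1},K_{j_2}],K_{j_3}],\dots,K_{j_{n-1}}],\qquad N_i=[R_i,R_i].$$
When $n=2$ this means $R_i=K_{j_1}$. Both subgroups are normal in $\La$, and both lie in $K_j$ for every $j\ne i$. For $i\ne j$, the subgroup $[R_i,R_j]\le R_i\cap R_j$ lies in $\ker\pi$, which is central. So for each $y\in R_j$, the map $x\mapsto[x,y]$ is a homomorphism from $R_i$ to an abelian group, and it kills $N_i$. Hence $N_i$ commutes with $N_j$.

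We claim that $\pi_i(N_i)$ is infinite. Let $E_i=\bigcap_{j\ne i}M_j$. Since each $K_j$ is dense in $M_j$, the closure of $R_i$ contains $\gamma_{n-1}(E_i)$. It follows that the closure of $N_i$ contains a term of the derived series of $E_i$. By (c), $\pi_i(E_i)$ contains $U_i^{(m)}$, so the closure of $\pi_i(N_i)$ contains a term of the derived series of $U_i$. If $\pi_i(N_i)$ were finite, this term would be finite and would meet some open normal subgroup of $U_i$ trivially. Then $G_i$ would be virtually solvable, and so would $\La_i$, contradicting $\bb(\La_i)>0$.

Theorem \ref{t:cup}, with $k=2$, now shows that $\pi(\La)\le\prod\La_i$ is virtually surjective on pairs. By Lemma \ref{l:vsp}(2), $\pi(\La)$ is closed in the profinite topology of $\prod\La_i$. The profinite completion of $\prod\La_i$ is $\prod G_i$, and the closure of $\pi(\La)$ in it is $\pi(\wh{\La})$. The asserted equality follows.
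\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The groups $G_i=\wh{\G}_i$ have positive Betti gradient, by Corollary \ref{c:luck}. The given isomorphism $\pi\colon\wh{\La}\to\prod G_i$ satisfies (a), (b) and (c). So Theorem \ref{t:general} gives $\La=\prod\pi_i(\La)$. In particular $\pi_i(\La)=\La\cap\wh{\G}_i$, and this group has completion $\wh{\G}_i$.
\end{proof}

Corollary \ref{c:rigid} follows, since a direct factor of a finitely presented, residually finite group is again finitely presented and residually finite.

\begin{proof}[Proof of Theorem \ref{t:genus}]
We may assume $n\ge2$. By Theorem \ref{t:subdirect}, $\G$ is virtually surjective on pairs. So is every subgroup of finite index in $\G$, and by Lemma \ref{l:vsp}(2) each of these subgroups is closed in $\prod\G_i$. Thus $\prod\G_i$ induces the full profinite topology on $\G$, which means that $\wh{\G}\to\prod\wh{\G}_i$ is injective.

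The kernel of $\wh{\G}\to\wh{\G}_i$ is the closure of the kernel of $\G\to\G_i$, so it is finitely generated by Lemma \ref{l:vsp}(3). By Lemma \ref{l:vsp}(1), the image of $\wh{\G}$ contains a term of the lower central series of an open subgroup of each $\wh{\G}_i$, and hence a term of its derived series. The embedding $\wh{\La}=\wh{\G}\to\prod\wh{\G}_i$ therefore satisfies (a), (b) and (c), and Theorem \ref{t:general} applies.
\end{proof}

Condition (b) lets us treat groups of the kind studied in \cite{BRS}, with no restriction on the hyperbolic base or on the number of factors.

\begin{corollary}\label{c:seifert}
For $i=1,\dots,n$, let $\G_i$ be a central extension of a finitely generated, non-elementary Fuchsian group $\Delta_i$ by a finitely generated abelian group. Every finitely presented, residually finite group $\La$ with $\wh{\La}\cong\prod\wh{\G}_i$ is a central extension of a product $\La_1\times\dots\times\La_n$ with $\wh{\La}_i\cong\wh{\Delta}_i$.
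\end{corollary}

\begin{proof}
The kernel of the epimorphism $\prod\wh{\G}_i\to\prod\wh{\Delta}_i$ is the closure of a finitely generated central subgroup, so it is finitely generated and central. Since $\bb(\Delta_i)>0$, Theorem \ref{t:general} applies.
\end{proof}

\section{Grothendieck pairs: proof of Proposition \ref{p:sharp}}\label{s:pairs}

Let $Q$ be Higman's group. It is infinite, it has an aspherical presentation with four generators and four relators, it has no non-trivial finite quotients, and $H_1(Q,\Z)=H_2(Q,\Z)=0$; see \cite{BG}. Given epimorphisms $f_i\colon\G_i\to Q$ with kernels $N_i$, where $\G_1$ and $\G_2$ are finitely generated, form the fibre product
$$P=\{(x,y)\in\G_1\times\G_2: f_1(x)=f_2(y)\}.$$
Then $P/(N_1\times N_2)\cong Q$, and $P$ is finitely generated because $Q$ is finitely presented. The next lemma is the criterion of \cite{PT,BG}. We recall the proof because we need it for two different factors.

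\begin{lemma}\label{l:PT}
The inclusion $P\hookrightarrow\G_1\times\G_2$ induces an isomorphism of profinite completions.
\end{lemma}

\begin{proof}
Each $N_i$ is dense in $\wh{\G}_i$, so the induced map is onto. Let $L\lhd P$ have finite index. Then $L\cap N_i$ is normal in $\G_i$, and $\G_i/(L\cap N_i)$ is an extension of a finite group $A_i$ by $Q$. The centralizer of $A_i$ has finite index, so it maps onto $Q$, with central kernel. Since $H_1(Q,\Z)=H_2(Q,\Z)=0$, this central extension splits, and $\G_i/(L\cap N_i)\cong A_i\times Q$. Hence there is a subgroup $U_i\le\G_i$ of finite index with $U_i\cap N_i=L\cap N_i$.

Put $L'=P\cap(U_1\times U_2)$. Then $L'\cap(N_1\times N_2)\le L$, and $L'$ maps onto $Q$. So the image of $L'$ in the finite group $P/L$ is a quotient of $Q$, and $L'\le L$. This proves injectivity.
\end{proof}

\begin{lemma}\label{l:indec}
Suppose that neither $\G_1$ nor $\G_2$ is generated by two infinite subgroups that commute with each other. Then $P$ is not a direct product of two infinite groups.
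\end{lemma}

\begin{proof}
Suppose $P=P_1\times P_2$ with both factors infinite. In each $\G_i$, one of $P_1$ and $P_2$ has finite image. Neither has finite image in both. So, after renumbering, $P_1\cap N_1$ has finite index in $P_1$ and $P_2\cap N_2$ has finite index in $P_2$. Then $N_1\times N_2$ has finite index in $P$, whereas $Q$ is infinite.
\end{proof}

For Proposition \ref{p:sharp}(1), map each $\G_i$ onto $Q$ through $F_4$. The fibre product has the required properties, by Corollary \ref{c:commute} and the two lemmas.

For (2), Wise's version of the Rips construction \cite{Wi} provides a residually finite hyperbolic group $H$ and an epimorphism $H\to Q$ with finitely generated kernel. Let $P\le F_4\times H$ be the fibre product. The asymmetric 1-2-3 Theorem \cite[Theorem B]{BHMS2} states that the fibre product of two finitely presented groups over a group of type $\mathrm F_3$ is finitely presented, provided that one of the two kernels is finitely generated. So $P$ is finitely presented. A non-elementary hyperbolic group is not generated by two infinite commuting subgroups, so Lemmas \ref{l:PT} and \ref{l:indec} complete the proof. \qed

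\section{Closing Remarks}\label{s:last}

Theorem \ref{t:main} reduces the study of a product, among finitely presented groups, to the study of its factors. It gives no information about the profinite rigidity of the factors themselves. In particular, we have not addressed Remeslennikov's question for $F_r$.

For their examples, the authors of \cite{BRS} also describe the groups with the given completion that are merely finitely generated: all of them are subgroups of the product, forming Grothendieck pairs with it. We have not proved this in the generality of Theorem \ref{t:main}. For two factors it would follow, with $\La_1\times\La_2$ as the product, if Theorem \ref{t:descent} held for all finitely generated $\La$. Our proof of that theorem depends on Corollary \ref{c:luck}, and approximation of $\bb$ by Betti numbers of finite-index subgroups fails for finitely generated groups in general \cite{LO}.

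When the factors have $\bb=0$, Proposition \ref{p:sharp}(2) shows that one cannot expect a finitely presented group $\La$ with $\wh{\La}\cong\wh{\G}_1\times\wh{\G}_2$ to split. It is natural to ask whether, for residually finite, non-elementary hyperbolic groups $\G_i$, the projection of $\La$ to $\wh{\G}_i$ must still have completion $\wh{\G}_i$. By Theorem \ref{t:descent}, this holds for each index $i$ with $\bb(\G_i)>0$, whatever the other factor may be.

\end{document}
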